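\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{theo}{Theorem}
\newtheorem{lema}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{definition}[theo]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calZ}{\mathcal{Z}}

\begin{document}
\title{Equisingularity and vanishing homotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This article is about the topological triviality of a holomorphic family of germs $(X_t,O)\subset(\CC^N,O)$, $t\in T$, with no restriction on their dimension, codimension or singularities. The standard way to prove triviality is to stratify the total space so that Whitney's conditions hold and to apply Thom's first isotopy lemma. The example of Brian\c{c}on and Speder~\cite{BS} shows that these conditions are not necessary. We give a condition which is necessary and sufficient.

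Suppose that $T\times\{O\}$ is a stratum. We say that another stratum $A$ has \emph{no vanishing homotopy} if, roughly speaking, the inclusion
\[A_t\cap B_\delta\hookrightarrow A_t\cap B_\epsilon,\qquad \delta\ll|t|\ll\epsilon,\]
is a homotopy equivalence (see Definition~\ref{vh}). This condition looks at one complex manifold at a time, and ignores how the strata are attached to each other. Nevertheless it determines exactly when the isotopy lemma holds. A \emph{retraction} at a point $x$ is a holomorphic germ which restricts to a coordinate system on the stratum through $x$.

\medskip
\noindent\textbf{Theorem A.} {\it For a complex analytic stratification the following are equivalent.
\begin{itemize}
\item It is equisingular: at every point $x$, every holomorphic germ which is a submersion on the stratum through $x$ has a topological trivialisation preserving the strata.
\item At every point $x$, every retraction is a submersion on all the strata near $x$ and has no vanishing homotopy on any of them.
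\end{itemize}}
\medskip

The submersion requirement is automatic under Whitney's condition (a), so the absence of vanishing homotopy takes the place of condition (b). Theorem~A follows by induction from a statement about a single family.

\medskip
\noindent\textbf{Theorem B.} {\it Suppose that a stratified family of germs is equisingular outside $T\times\{O\}$; for instance, that its other strata are submersive over $T$ and satisfy Whitney's conditions among themselves. Then it has a topological trivialisation preserving the strata if and only if no stratum has vanishing homotopy.}
\medskip

Applying this to the ambient space, we find that equisingularity does not depend on the embedding.

\medskip
\noindent\textbf{Theorem C.} {\it
\begin{itemize}
\item If a stratification of a nowhere dense analytic subset $X$ of a complex manifold $M$ is equisingular, then so is the stratification of $M$ obtained by adding $M\setminus X$.
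\item Suppose that a stratified family of germs is Whitney regular outside $T\times\{O\}$ and has an abstract trivialisation preserving the strata. Then it has an ambient one. If it is a family of hypersurfaces $f_t^{-1}(0)$, then $f_t$ is topologically $R$-equisingular.
\end{itemize}}
\medskip

Fern\'andez de Bobadilla and Pe Pereira~\cite{BP} proved that a family of surfaces in $\CC^3$ is topologically $R$-equisingular if it is equisingular at the singular locus and at the normalisation. They applied this to parametrised surfaces, where the condition is read on the double point curve. Both statements have a counterpart in all dimensions.

\medskip
\noindent\textbf{Corollary D.} {\it Let $X$ be a stratified family of germs which is Whitney regular outside $T\times\{O\}$.
\begin{itemize}
\item If the normalisation of $X$ has a trivialisation preserving the preimages of the strata, then $X$ has an ambient trivialisation. In the case of hypersurfaces the family of equations is topologically $R$-equisingular.
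\item Suppose that $X$ is the image of a family of parametrisations $\varphi_t:(\CC^n,O)\to(\CC^N,O)$, $n<N$, and that the components of the preimages of the strata form a stratification which is Whitney regular outside the stratum $T\times\{O\}$. If the complement of its open stratum has an abstract trivialisation preserving the strata, then $\varphi_t$ is topologically $\calA$-equisingular.
\end{itemize}}
\medskip

The model for Theorem~B is the theorem of L\^e and Ramanujam~\cite{LR} on isolated hypersurface singularities, completed by Timourian~\cite{Ti} and King~\cite{Ki} and extended to one-dimensional critical sets in~\cite{Bo}. These results rest on $h$-cobordism arguments, which leave out complex surfaces. For general stratifications this gap cannot be avoided by taking the dimension large, because a germ of any dimension may have strata of complex dimension two. Quinn's stratified $h$-cobordism theorem~\cite{Qu} has the same gap, and has torsion obstructions besides. The converse to the isotopy lemma due to L\^e and Teissier~\cite{LT} goes in another direction: it recovers Whitney's conditions from the triviality of all generic plane sections.

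The $\mu$-constant problem for isolated surface singularities in $\CC^3$ was solved recently in~\cite{OA}. We borrow the central idea of that work, which is to compare an Euler characteristic with the logarithmic Bogomolov--Miyaoka--Yau inequality on a semistable minimal model. The proof in~\cite{OA} is completed by theorems on Gorenstein and hypersurface singularities, and these are not available for the closure of a stratum. Here the total space need not be $\QQ$-Gorenstein, the special fibre need not be normal, and there is a boundary divisor. We show that the topological hypothesis rules out small modifications, and we then construct a model which is locally analytically trivial.

For strata of higher dimension we use Stallings' engulfing, which does not see Whitehead torsion. It needs connectivity from both ends of the cobordism. One end is given by the hypothesis and the other by the local Lefschetz theorem. The passage from single fibres to the family follows the idea of the bundle theorem in~\cite[Essay II]{KS}.

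Three limits of the results should be kept in mind. The criterion is homotopical, and we do not reduce it to numerical invariants. Our trivialisations are local over $T$ and preserve a given stratification; in particular L\^e's Conjecture, which appears in~\cite{BP}, is neither used nor proved. Finally, we obtain $R$-equisingularity only under Whitney's conditions outside $T\times\{O\}$.

\section{Setting}

Let $X$ be a closed analytic subset of a complex manifold $M$. A \emph{stratification} of $X$ is a locally finite partition into complex submanifolds of pure dimension such that, for each stratum $A$, the sets $\overline A$ and $\overline A\setminus A$ are analytic and are unions of strata. A homeomorphism or an embedding is \emph{stratified} if it preserves the strata.

A holomorphic germ $\pi:(M,x)\to(\CC^k,0)$ is \emph{trivial at} $x\in X$ if there is a stratified homeomorphism germ
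\[(\CC^k,0)\times(X\cap\pi^{-1}(0),x)\to(X,x)\]
over $\CC^k$. It is a \emph{retraction} if its restriction to the stratum through $x$ is a local biholomorphism. The stratification is \emph{equisingular} if every retraction at every point is trivial. A germ which is a submersion on the stratum through $x$ can be completed to a retraction by adding components, so this agrees with the wording of Theorem~A.

Given a retraction, we choose coordinates in which $M$ is a neighbourhood $U$ of $x=(0,O)$ in $T\times\CC^N$, where $T$ is a ball in $\CC^k$, the retraction is the projection $\tau$ onto $T$, and the stratum through $x$ is $T\times\{O\}$. As in~\cite{BP}, this stratum is also written $T$, and $A_t\subset\CC^N$ is the fibre of a set $A$. This is what we mean by a stratified family of germs. We shrink $T$ whenever it is convenient. The open ball of radius $\epsilon$ in $\CC^N$ is $B_\epsilon$. The \emph{relative dimension} of a stratum $A$ is $\dim A-\dim T$, and near $x$ it is positive for $A\neq T$. A function $f$ on $U$ is \emph{topologically $R$-equisingular} if there is a homeomorphism germ $\Phi$ of $U$ over $T$, fixing $T$, with $f\circ\Phi(t,z)=f_0(z)$.

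\begin{definition}\label{outside}
The family is \emph{equisingular outside $T$} if at every $y\in X\setminus T$ close to $x$ the germ $\tau-\tau(y)$ can be completed to a retraction which is trivial at $y$.
\end{definition}

By Thom's first isotopy lemma~\cite{Mt}, this holds if $X\setminus T$ is Whitney stratified and $\tau$ is a submersion on each stratum.

\begin{definition}\label{vh}
A union of strata $A$ has \emph{no vanishing homotopy} if for every small $\epsilon>0$ there are $\epsilon'\in(0,\epsilon)$ and a neighbourhood $T'$ of $0$ with the following property. For $t\in T'$, for $\delta$ small enough (depending on $t$) and for $j\geq0$, every map
\[(D^j,\partial D^j)\to(A_t\cap B_{\epsilon'},A_t\cap B_\delta)\]
can be deformed inside $A_t\cap B_\epsilon$, relative to $\partial D^j$, to a map into $B_\delta$.
\end{definition}

In the Whitney case just mentioned, $A_t\cap B_{\epsilon'}\subset A_t\cap B_\epsilon$ is a homotopy equivalence for small $t$, and we recover the condition of the Introduction.

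We will use two classical facts repeatedly.
\begin{enumerate}[(F1)]
\item A holomorphic map between manifolds which is a topological submersion is a submersion. Indeed, its composition with a non-zero linear form has acyclic Milnor fibres, hence no critical points by~\cite{AC}.
\item If $A$ is a smooth, dense, Zariski open subset of $\overline A$, the normalisation of $\overline A$ is determined by the topology of the pair $(\overline A,A)$: its points over $y$ are the local components of $A$ at $y$. Homeomorphisms of such pairs lift to the normalisations (compare~\cite[Section 3]{BP}).
\end{enumerate}

\begin{lema}\label{necessary}
If $\tau$ is trivial at $x$, then it is a submersion on every stratum near $x$ and no stratum has vanishing homotopy.
\end{lema}
\begin{proof}
The first assertion is (F1). Given $\epsilon$, take a trivialisation $\Phi$ defined on $T'\times(X_0\cap B_r)$, with $r$ a radius of conical structure, whose image lies in $T'\times B_\epsilon$ and contains $X\cap(T'\times B_{\epsilon'})$. Fix $t$. The sets $\Phi_t(A_0\cap B_\rho)$, $\rho\leq r$, and the sets $A_t\cap B_\delta$, $\delta$ small, form two mutually cofinal families. Within each family the inclusions are homotopy equivalences. Hence $A_t\cap B_\delta\subset\Phi_t(A_0\cap B_r)$ is a homotopy equivalence too.
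\end{proof}

The next lemma is a form of the local Lefschetz theorem.

\begin{lema}\label{lefschetz}
Let $V$ be a smooth Zariski open subset, of pure dimension $d$, of an analytic set defined near $\overline B_b$, with $O\notin V$. For $0<a<b$ the pair $(V\cap B_b,V\cap B_b\setminus\overline B_a)$ is $(d-1)$-connected.
\end{lema}
\begin{proof}
Take a Whitney stratification of $(\overline V,\overline V\setminus V)$ and a stratified Morse function close to $-|z|^2$. At a critical point on a stratum of dimension $j$ the tangential index is at least $j$. The normal Morse data of $V$ are $(d-j-1)$-connected~\cite[Part II, Chapters 3--5]{GM}. So, up to homotopy, only cells of dimension at least $d$ are attached as we move inwards.
\end{proof}

\section{Equisingularity at the surface strata}

In this section $(\calY,y)$ is a normal threefold germ, $\tau:\calY\to\Delta$ is a function to a disc with coordinate $s$, and $\sigma$ is either $\{y\}$ or a section through $y$. We assume that $\tau$ is smooth outside $\sigma$. We work with a Milnor tube, so the fibres $Y_s$ are compact with boundary $\partial Y_s$, and are normal for $s\neq0$. These assumptions survive a base change $s\mapsto s^m$, since the new total space is $S_2$ and is smooth outside $\sigma$.

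We use the birational geometry of threefolds projective over $(\calY,y)$, with the terminology of~\cite{KM}. Apart from semistable reduction, the negativity lemma and relative Kawamata--Viehweg vanishing, we need two statements. The minimal model program for a $\QQ$-factorial dlt threefold pair bimeromorphic to $\calY$ ends with a model whose log canonical divisor is semiample over $\calY$. A log canonical pair has a crepant $\QQ$-factorial dlt blow-up. For the analytic category see~\cite[Theorems 1.7 and 1.21]{Fu1}, \cite{EH} and~\cite{Fu2}.

\subsection{Families with acyclic fibres}
The boundary of the Milnor tube is an open book with page $Y_s$, whose monodromy is the identity on $\partial Y_s$. The conical structure and excision give
\begin{equation}\label{book}
H_i(\calY\setminus\sigma,\,Y_s\setminus\sigma)\cong H_{i-1}(Y_s\setminus\sigma,\,\partial Y_s).
\end{equation}

\begin{lema}\label{nosmall}
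Suppose that $Y_s$ has the rational homology of a point. Let $g:\calZ\to\calY$ be a projective modification, with $\calZ$ normal, which is an isomorphism outside $\sigma$. Then either $g$ is an isomorphism, or $g^{-1}(y)$ lies in the union of the exceptional divisors.
\end{lema}
\begin{proof}
Let $H$ be a $g$-ample line bundle, and $p:\tilde\calZ\to\calZ$ a resolution which is an isomorphism over $\calY\setminus\sigma$. We claim that $c_1(H)$ vanishes in $H^2(\calY\setminus\sigma;\QQ)$. If $\sigma=\{y\}$, this group is zero by~(\ref{book}) and Lefschetz duality. If $\sigma$ is a section, let $L_s$ be the link of $(Y_s,\sigma(s))$. The cobordism between $L_s$ and $\partial Y_s$ is a rational homology cobordism, so~(\ref{book}) gives $H^2(\calY\setminus\sigma;\QQ)\cong H^2(L_s;\QQ)$. A line bundle on a resolution of a normal surface germ has torsion Chern class on the link, because the intersection matrix is non-degenerate~\cite{Mu}. This proves the claim.

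It follows that $p^*H\equiv-G$ for a $\QQ$-divisor $G$ exceptional over $\calY$. By the negativity lemma~\cite[Lemma 3.39]{KM}, $G$ is effective, and its support either misses the fibre over $y$ or contains it. In the first case $H$ is numerically trivial on $g^{-1}(y)$, so $g$ is an isomorphism. In the second, suppose that $w\in g^{-1}(y)$ lies on no exceptional divisor of $g$. Over a neighbourhood of $w$ the divisor $G$ is $p$-exceptional and $p$-numerically trivial, hence zero. This contradicts $p^{-1}(w)\subset\mathrm{Supp}\,G$.
\end{proof}

\begin{lema}\label{acyclic}
If $\sigma=\{y\}$ and $Y_s$ has the integral homology of a point, then $\tau$ is smooth at $y$.
\end{lema}
\begin{proof}
A base change does not alter $Y_0$. So we may take a projective resolution $g:\calZ\to\calY$, an isomorphism outside $y$, whose central fibre $Z_0=Y'+V$ is reduced with simple normal crossings. Here $Y'$ is the strict transform of $Y_0$ and $V=\sum V_i=g^{-1}(y)$. By~(\ref{book}) the groups $H_1(\calY\setminus y;\ZZ)$ and $H^2(\calY\setminus y;\ZZ)$ vanish. Therefore $K_\calZ\equiv-\sum a_iV_i$ with \emph{integers} $a_i$.

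Suppose that $a:=\max a_i\geq0$. The divisor $G:=aZ_0-\sum a_iV_i$ is effective, does not contain all of $V$, and is numerically equivalent to $K_\calZ$. Moreover $G-V\sim G+Y'$ and $(G+Y')|_{Y'}\equiv K_{Y'}$. By relative vanishing on $\calZ$ and on $Y'$, neither $\calO(G)$ nor $\calO(G-V)$ has higher direct images. So $\calO_V(G)$ has a non-zero section and no higher cohomology. Since Euler characteristics are numerical invariants,
\[\chi(V,\omega_\calZ|_V)=\chi(V,\calO_V(G))>0.\]
On the other hand $\omega_\calZ\cong\Omega^2_{\calZ/\Delta}(\log Z_0)$, and by~\cite[Section 2]{Ste} the spectral sequence
\[E_1^{pq}=H^q\bigl(V,\Omega^p_{\calZ/\Delta}(\log Z_0)\otimes\calO_V\bigr)\Longrightarrow H^{p+q}(Y_s;\CC)\]
degenerates at $E_1$. As $Y_s$ is acyclic, $\omega_\calZ|_V$ has no cohomology at all. This is a contradiction.

Hence $K_\calZ$ is numerically equivalent to an effective divisor with support $V$. By the negativity lemma the $K_\calZ$-minimal model program over $\calY$ contracts every $V_i$. By Lemma~\ref{nosmall} its outcome is $\calY$ itself, so $\calY$ is terminal. It has index one because $H_1(\calY\setminus y;\ZZ)=0$, and is then a hypersurface singularity~\cite[Corollary 5.38]{KM}. Thus $Y_0$ is an isolated complete intersection singularity with Milnor number zero, that is, a smooth germ.
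\end{proof}

\subsection{A locally trivial model}

\begin{lema}\label{local}
Let $(\calZ,w)$ be a klt threefold germ. Let $G_1,G_2$ be reduced $\QQ$-Cartier divisors through $w$ such that $(\calZ,G_1+G_2)$ is log canonical. There is a finite Galois cover of germs $\tilde\calZ\to\calZ$, unramified over the smooth locus, on which $G_i$ has an equation $u_i$. The map $(u_1,u_2):\tilde\calZ\to\CC^2$ is either smooth, or is the projection of
\[\{x_1x_2=p(u_1,u_2)\},\qquad p(0,0)=0.\]
It is smooth if $w$ is not a log canonical centre.
\end{lema}
\begin{proof}
Take the Galois closure of the cyclic covers which make $G_1$ and $G_2$ Cartier. The klt and log canonical properties pass to the cover, and log canonical centres correspond~\cite[Proposition 5.20]{KM}. In particular $\tilde\calZ$ is Cohen--Macaulay and $(u_1,u_2)$ is flat. By adjunction, applied twice, the curve $u_1=u_2=0$ is semi-log canonical, so it is smooth or a node~\cite[Chapters 4 and 5]{Ko}. The normal form comes from the versal deformation of the node. The two branches of a node are log canonical centres, and then so is their intersection.
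\end{proof}

\begin{prop}\label{surfaces}
Let $\sigma$ be a section. Let $\calD\subset\calY$ be a reduced divisor, empty or containing $\sigma$, which is smooth over $\Delta$ outside $\sigma$. Put $W_s:=Y_s\setminus(D_s\cup\sigma)$. Suppose that, for $s\neq0$, each of the spaces $W_s$ and $D_s\setminus\sigma$ is homotopy equivalent, through the inclusion, to its intersection with a small ball centred at $\sigma(s)$. Then for small $s$ there is a homeomorphism of triples $(Y_0,D_0,y)\cong(Y_s,D_s,\sigma(s))$.
\end{prop}
\begin{proof}
By the Thom isomorphism along $D_s\setminus\sigma$, the inclusion of the link $L_s$ in $Y_s\setminus\sigma$ is a homology equivalence. So $Y_s$ is acyclic and Lemma~\ref{nosmall} applies. Also $\chi(W_s)=0$, as $W_s$ has the homotopy type of a link complement in a closed $3$-manifold. The statement is insensitive to base change. We will lift $\partial/\partial s$ to local holomorphic vector fields on a modification of $\calY$.

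\smallskip
\noindent\textbf{Step 1.} Suppose that $\calD=\emptyset$ and that $(Y_s,\sigma(s))$ is klt for $s\neq0$. This germ is a quotient $\CC^2/\Gamma$, with $\pi_1(W_s)=\Gamma$ finite. By Lemma~\ref{lefschetz} the group $\pi_1(\partial Y_s)$ surjects onto $\Gamma$, so the monodromy acts trivially on $\Gamma$. The open book then gives $\pi_1(\calY\setminus\sigma)=\Gamma$. Extend the universal cover of $\calY\setminus\sigma$ to a finite normal cover $\tilde\calY\to\calY$. Its fibres over $s\neq0$ are smooth and contractible, so $\tilde\calY$ is smooth over $\Delta$ by Lemma~\ref{acyclic}. The preimage of $\sigma$ is a section. Lift $\partial/\partial s$ to a vector field tangent to it, and average over $\Gamma$. We obtain a lift on $\calY$ tangent to $\sigma$, and go to Step~4.

\smallskip
\noindent\textbf{Step 2.} In the remaining cases take, after a base change, a semistable log resolution which is an isomorphism outside $\sigma$. On every model $g:\calZ\to\calY$, let $\calB$ be the sum of the strict transform of $\calD$ and the exceptional divisors which dominate $\Delta$, and let $V_i$ be the exceptional divisors over $y$. The minimal model program leads to a $\QQ$-factorial dlt pair $(\calZ,\calB+Z_0)$, with $Z_0$ reduced and $K_\calZ+\calB+Z_0$ semiample over $\calY$.

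For $s\neq0$ the set $g^{-1}(\sigma(s))$ lies in $\calB$. This is clear if it is a curve. If it is a point then $(Y_s,D_s)$ is dlt, so $\calD\neq\emptyset$ because we are not in the case of Step~1. Hence $Z_s\setminus\calB=W_s$. By Lemma~\ref{nosmall} we also have
\begin{equation}\label{fibre}
g^{-1}(y)\subset\calB\cup\bigcup V_i.
\end{equation}
Let $F_w$ be the Milnor fibre of $\tau\circ g$ at $w$, and $e(w):=\chi(F_w\setminus\calB)$. Nearby cycles commute with proper direct images, so
\begin{equation}\label{euler}
0=\chi(W_s)=\int_{g^{-1}(y)}e\,d\chi.
\end{equation}

We compute $e(w)$. If three components of $\calB+Z_0$ pass through $w$, the pair has normal crossings there. If two do, it has normal crossings on the cover of Lemma~\ref{local}, which is unramified over $F_w\setminus\calB$. In both cases a finite cover of $F_w\setminus\calB$ has the homotopy type of a torus of positive dimension, and $e(w)=0$. By~(\ref{fibre}) the other points lie in the sets $V_i\setminus B_i$, where $B_i$ is the curve cut on $V_i$ by the other components. There $Z_0$ is a normal surface. So $e=1$ except at finitely many points, at which $e\geq1$ because smoothings of normal surface singularities have $b_1=0$~\cite{GS}.

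Outside $B_i$ the divisor $V_i$ is normal and Cartier. Adjunction therefore gives $(K_\calZ+\calB+Z_0)|_{V_i}=K_{V_i}+B_i$, and $(V_i,B_i)$ is dlt. For a projective log canonical surface pair with reduced boundary and semiample $K+B$, the square $(K+B)^2$ is at most three times the orbifold Euler number of the complement of $B$~\cite{La}. This number is at most the ordinary Euler characteristic. As in~\cite{OA}, we deduce from~(\ref{euler}) that
\[0\geq\sum_i\chi(V_i\setminus B_i)\geq\frac13\sum_i(K_{V_i}+B_i)^2.\]
All the squares are non-negative, so they vanish. Thus the morphism to the log canonical model $\calZ^c$ contracts every $V_i$.

\smallskip
\noindent\textbf{Step 3.} From now on $\calZ$ denotes a $\QQ$-factorial dlt blow-up of the pair $(\calZ^c,\calB)$, in which the central fibre is not included. The divisors it extracts have log discrepancy zero. They dominate $\Delta$, because $(\calZ^c,\calB+Z^c_0)$ is log canonical. So $(\calZ,\calB+Z_0)$ is log canonical, $\calZ$ is klt, and there are no divisors $V_i$. The proofs of~(\ref{fibre}) and~(\ref{euler}) apply to this model, and now $g^{-1}(y)\subset\calB$.

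At $w\in g^{-1}(y)$ apply Lemma~\ref{local} to $\calB$ and $Z_0$, with equations $u$ and $s$. If $(u,s)$ is smooth then $e(w)=0$. Otherwise the cover is $\{x_1x_2=p(u,s)\}$, and $e$ vanishes at the other points of $g^{-1}(y)$ near $w$. We have $p(u,0)\not\equiv0$, since $\calZ\setminus\calB$ is smooth over $\Delta$. The cover of $F_w\setminus\calB$ projects to the punctured $u$-disc. Its fibres are annuli, except over the zeros of $p(\cdot,s)$, where they are contractible. So $e(w)$ is a positive multiple of the number of small non-zero roots of $p(\cdot,s)$.

The integral~(\ref{euler}) is therefore a finite sum of non-negative terms, and there are no such roots. By the Weierstrass preparation theorem $p$ is a power of $u$ times a unit, and the unit can be absorbed in $x_1$. In either case $\partial/\partial s$ is now a vector field on the cover, tangent to $\{u=0\}$. Its average over the Galois group descends to a lift of $\partial/\partial s$ near $w$, tangent to each component of $\calB$.

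If $g$ is not an isomorphism, $g^{-1}(\sigma)$ is the union of the exceptional divisors, so the lift is tangent to it. Suppose that $g$ is an isomorphism. Then the flow of the lift shows that $(\calY,\calD)$ is analytically trivial. Either its singular locus is $\sigma$, and the lift is tangent to $\sigma$, or it is smooth over $\Delta$, and we can choose a lift tangent to $\sigma$.

\smallskip
\noindent\textbf{Step 4.} Outside $g^{-1}(\sigma)$ local lifts exist by smoothness, and along the boundary we take smooth lifts tangent to it. Glue all of them with a smooth partition of unity. The local fields preserve the ideals of $g^{-1}(\sigma)$ and of the strict transform of $\calD$. Along a trajectory of the glued field, generators of these ideals satisfy a linear differential equation. So the flow preserves both sets. By properness it gives a homeomorphism $Z_0\to Z_s$, which descends to the required one.
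\end{proof}

Steps~2--4 use only the rational homology of the strata. In Step~1 this would not be enough: the cone over the rational normal quartic has a smoothing whose Milnor fibre is a rational homology ball.

\section{Topological equisingularity}

Throughout this section the family $X\subset T\times\CC^N$ is equisingular outside $T$, and $X'\subset X$ is a closed union of strata, none of which has vanishing homotopy. For Theorem~B we will take $X'=X$.

\subsection{Charts and cuts}
An analytic germ is a cone. So, by Definition~\ref{outside}, each point of $A_t$, with $A\neq T$, has a stratified neighbourhood $\RR^m\times cQ$ in $X_t$. Here $cQ$ is the open cone over a compact filtered space, and its vertex corresponds to $A_t$. Thus $\tau:X\setminus T\to T$ is a stratified topological submersion with locally cone-like fibres. For such maps Siebenmann's union theorem~\cite[Section 6]{Si} gives the following.

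\begin{lema}\label{charts}
Every compact subset of $X_t\setminus O$ has a neighbourhood $V$ in $X_t\setminus O$ whose inclusion extends to a stratified open embedding $T'\times V\to X$ over a neighbourhood $T'$ of $t$.
\end{lema}

From now on an \emph{isotopy} is a stratified isotopy which starts at the identity and has compact support.

\begin{lema}\label{extend}
Let $V$ be open in $X_t\setminus O$. Every isotopy of $A_t\cap V$ extends to an isotopy of $V$ which fixes all the other strata of dimension at most $\dim A_t$.
\end{lema}
\begin{proof}
By~\cite[Corollary 1.3]{EK} the isotopy is a finite composition of isotopies $g_\lambda$, each supported in the factor $\RR^m$ of a chart $\RR^m\times cQ\subset V$. Extend each of them by $(a,[q,r])\mapsto(g_{\lambda\max(1-r,0)}(a),[q,r])$.
\end{proof}

For small $\epsilon_0$ the spheres of radius less than $\epsilon_0$ are transverse to the strata of $X_0$, and there is a stratified homeomorphism $X_0\cap B_{\epsilon_0}\setminus O\cong L\times(0,\epsilon_0)$ whose second component is the norm. Fix $\epsilon<\epsilon_0/6$, and let $\epsilon'$ satisfy Definition~\ref{vh} for all the strata of $X'$. Lemma~\ref{charts} gives a stratified open embedding over $T$
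\[\phi:T\times L\times(\epsilon'/8,5\epsilon)\to X.\]
After shrinking $T$, the norm of $\phi_t(l,r)$ differs from $r$ by less than $\epsilon'/100$, and the image of $\phi_t$ contains all the points of $X_t$ with $\epsilon'/6\leq|z|\leq9\epsilon/2$. The sets $\phi(T\times L\times\{r\})$ play the role of the cuts of~\cite{Bo,BP}. For $\epsilon'/2\leq r\leq4\epsilon$ the punctured region enclosed by a cut is
\[E_t(r):=\phi_t\bigl(L\times(\epsilon'/8,r)\bigr)\cup(X_t\cap B_{\epsilon'/4}\setminus O).\]
Two such regions differ by a collar. We put
\[E_t:=E_t(3\epsilon),\qquad C_t:=\phi_t\bigl(L\times(\epsilon,3\epsilon)\bigr).\]

\begin{lema}\label{ends}
Let $A\subset X'$ be a stratum of relative dimension $d\geq1$.
\begin{enumerate}[(i)]
\item For small $\delta$, the inclusion $A_t\cap B_\delta\subset A_t\cap E_t$ is a homotopy equivalence.
\item The pair $(A_t\cap E_t,A_t\cap C_t)$ is $(d-1)$-connected.
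\end{enumerate}
\end{lema}
\begin{proof}
For (i), push a relative disc along the collar into $E_t(\epsilon'/2)\subset B_{\epsilon'}$ and apply Definition~\ref{vh}. For (ii), the inclusion
\[\bigl(E_t(2\epsilon),\phi_t(L\times(7\epsilon/4,2\epsilon))\bigr)\subset(E_t,C_t)\]
is a homotopy equivalence of pairs on each stratum. On $A_t$ it factors through the pair of Lemma~\ref{lefschetz} with $a=3\epsilon/2$ and $b=5\epsilon/2$.
\end{proof}

\subsection{Strata of small dimension}

\begin{prop}\label{small}
Let $A\subset X'$ be a stratum of relative dimension $1$ or $2$. For every $t$ close to $0$, the normalisation of $\overline{A_t}\cap B_{2\epsilon}\setminus O$ is homeomorphic to $P\times\RR$, with $P$ compact, in such a way that $A_t$ corresponds to $(P\setminus K)\times\RR$ for a closed subset $K$. The ends $-\infty$ and $+\infty$ correspond to $|z|\to0$ and $|z|\to2\epsilon$.
\end{prop}
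\begin{proof}
In relative dimension $1$, the map $(\tau,|z|)$ is a proper submersion on $A$ over $T\times[\epsilon',2\epsilon]$. So $A_t\cap B_\delta\subset A_t\cap B_{2\epsilon}$ is a homotopy equivalence, and the surface between the two spheres is a union of annuli.

In relative dimension $2$ the assertion holds for $t=0$ by the conical structure. By (F2), its validity for $t$ depends only on the topological type of $\overline B_{2\epsilon}$ with its subsets $\{O\}$ and $A_t\cap\overline B_{2\epsilon}$. By Hardt's triviality theorem~\cite[Chapter 9]{vdD}, the set where it fails is subanalytic. If this set accumulates at $0$, it contains $\gamma(s)$ for all small $s>0$, for some real analytic arc $\gamma$ with $\gamma(0)=0$. Extend $\gamma$ to a holomorphic disc and pull back the family. The hypotheses are preserved, so it is enough to treat the case in which $T$ is a disc $\Delta$.

Let $\calY$ be the normalisation of $\overline A$, let $\sigma$ be the preimage of $T$, and let $\calD$ be the closure of the preimage of $\overline A\setminus(A\cup T)$.

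\smallskip
\noindent\textbf{Claim.} Outside $\sigma$, both $\calY$ and $\calD$ are smooth over $\Delta$.

\smallskip
This has to be checked at a point lying over a stratum $S$ of relative dimension $1$. By Definition~\ref{outside} and (F2), the pair $(\calY,\calD)$ is locally homeomorphic to $S\times(\CC,0)$, compatibly with a holomorphic map to $S$. In particular $\calD\to S$ is a local biholomorphism. Suppose that $\calY$ is singular along a curve. This curve lies in $\calD$, so at a generic point it is locally flat of real codimension $4$. Then the transversal normal surface has a simply connected link, and is smooth by~\cite{Mu}, a contradiction. So the singularities of $\calY$ are isolated. As $\tau$ is a topological submersion, it is smooth away from them by (F1), and at them by Lemma~\ref{acyclic}. This proves the Claim.

\smallskip
The function $|z|$ is a submersion on $Y_0\setminus\sigma$ and on $D_0\setminus\sigma$. Hence, for fixed $r>0$ and small $s$, the part of $(Y_s,D_s)$ with $r\leq|z|\leq2\epsilon$ is a product. Therefore $A_s\cap B_\delta\subset A_s\cap B_r$ is a homotopy equivalence, and the same holds for the strata in $\overline A\setminus(A\cup T)$.

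Take $r$ small, and consider the Milnor tube of $\calY$ at a point $y$ over $x$. The monodromy permutes the components of $Y_s$ transitively, since $\calY$ is normal, and it fixes $\partial Y_s$. So $Y_s$ is connected, and so is its part over $A_s$. The homotopy equivalence above then shows that $Y_s$ contains exactly one point of $\sigma$. Thus $\sigma$ is a section through $y$, and Proposition~\ref{surfaces} applies. It identifies $(Y_s,D_s,\sigma(s))$ with the cone $(Y_0,D_0,y)$, which proves the assertion.
\end{proof}

\subsection{An engulfing technique}
We shrink $T$ so that Proposition~\ref{small} holds for all $t$. We will use Stallings' theorem~\cite{St} (see also~\cite[Chapter 4]{Ru}) in this form. Let $V$ be an open subset of a PL $m$-manifold $W$, and let $J\subset W$ be a closed subpolyhedron of dimension at most $p\leq m-3$. If $J\setminus V$ is compact and $(W,V)$ is $p$-connected, then an isotopy of $W$ moves $V$ over $J$.

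\begin{prop}\label{engulf}
For every $t\in T$ and $\delta>0$ there is an isotopy of $E_t$ whose final homeomorphism $h$ satisfies $h(C_t)\cup B_\delta\supset X'_t\cap E_t$.
\end{prop}
\begin{proof}
We may assume that $\delta$ is small.

\smallskip
\noindent\textbf{Step 1.} We cover the strata of relative dimension at most $2$, by isotopies supported in $B_{2\epsilon}$. In each product $P\times\RR$ of Proposition~\ref{small}, the set $C_t$ contains a neighbourhood of the end $+\infty$. Choose $r_0$ and then $\delta'<\delta$ such that, for all the surface strata, $P\times(-\infty,r_0]$ lies over $B_\delta$ and $P\times[r_0,\infty)$ lies outside $B_{\delta'}$.

On the curve strata, push $C_t$ along $\RR$ until it covers everything outside $B_{\delta'}$, and extend by Lemma~\ref{extend}. Let $C'$ be the image of $C_t$. For a surface stratum, the preimage of $C'$ in $P\times\RR$ is open and contains $K\times[r_0,\infty)$ and some $P\times[r_1,\infty)$. So it contains $K'\times[r_0,\infty)$ for a neighbourhood $K'$ of $K$. Let $\beta_\lambda$ be a compactly supported flow on $\RR$ which moves no point upwards and has $\beta_1(r_1)\leq r_0$. Let $\kappa:P\to[0,1]$ vanish near $K$ and equal $1$ outside $K'$. Then
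\[(p,r)\mapsto(p,\beta_{\lambda\kappa(p)}(r))\]
is an isotopy of $A_t$ which moves $C'$ over $P\times[r_0,\infty)$. Extend it by Lemma~\ref{extend}. This does not disturb the other strata of relative dimension at most $2$, so we can treat the surface strata one after another.

\smallskip
\noindent\textbf{Step 2.} We add the remaining strata one at a time, in order of dimension, proving the statement for all $\delta$ at each stage. Let $A$ be the next stratum, $W:=A_t\cap E_t$ and $m:=\dim_\RR W\geq6$. Apply the inductive hypothesis with $\delta/2$, and let $C'$ be the resulting image of $C_t$. The set $E_t\setminus(C'\cup B_{\delta/2})$ is compact and misses $\overline{A_t}\setminus A_t$, so it meets $W$ in a compact set. Put $V_1:=W\cap C'$ and $V_2:=W\cap B_\delta$. Triangulate $W$ so finely that all but finitely many simplices lie in $V_1$ or in $B_{\delta/2}$.

By Lemma~\ref{ends}~(ii) the pair $(W,V_1)$ is $2$-connected. Stallings' theorem gives $h_1$ such that $h_1(V_1)$ contains the $2$-skeleton of every simplex which is not contained in $B_{\delta/2}$. Let $J$ be the finite complex generated by the simplices contained neither in $h_1(V_1)$ nor in $B_{\delta/2}$. Its $2$-skeleton lies in $h_1(V_1)$.

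Let $J_*$ be the subcomplex of the barycentric subdivision of $J$ formed by the simplices which miss the $2$-skeleton. It has dimension at most $m-3$. By Lemma~\ref{ends}~(i) and the conical structure, the inclusion $V_2\setminus\overline B_{\delta/2}\subset W\setminus\overline B_{\delta/2}$ is a homotopy equivalence. Applying Stallings' theorem to this pair we get $h_2$, equal to the identity on $\overline B_{\delta/2}$, with $h_2(V_2)\supset J_*$.

Each simplex of $J$ is a union of segments joining its $2$-skeleton to $J_*$, unless it lies in the $2$-skeleton. Sliding along these segments, and damping the motion outside $J$, gives an isotopy which preserves every simplex of $W$ and whose final map $\theta$ satisfies $\theta h_1(V_1)\cup h_2(V_2)\supset J$. The simplices outside $J$ are still covered. Therefore
\[h_2^{-1}\theta h_1(V_1)\cup V_2=W.\]
The extension of this isotopy given by Lemma~\ref{extend} fixes the earlier strata, so they remain covered.
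\end{proof}

\subsection{Proof of Theorems A and B}\label{proofs}
We take $X'=X$, replace $T$ by a smaller closed ball, and let $\calE$ be the union of the regions $E_t(4\epsilon)$. A \emph{move} is a compactly supported stratified homeomorphism of $\calE$ over $T$. A \emph{collar} is an embedding $\psi=H\circ\phi$ of $T\times L\times(\epsilon,4\epsilon)$, where $H$ is a move. We write $\psi\langle a\rangle$ for the open set $\psi(T\times L\times(a,4\epsilon))$.

\begin{lema}\label{parameters}
Given a collar $\psi$, numbers $\epsilon<a<b<4\epsilon$ and a compact set $Q\subset\calE$, there is a move $H$ which fixes $\psi\langle b\rangle$ pointwise and satisfies $H(\psi\langle a\rangle)\supset Q$.
\end{lema}
\begin{proof}
In a single fibre an isotopy with these properties, and with support disjoint from the closure of $\psi\langle b\rangle$, is given by Proposition~\ref{engulf}. Indeed, we may conjugate by the move which defines $\psi$, and by a reparametrisation of the last coordinate of $\phi$ taking $(\epsilon,3\epsilon)$ to $(a,b)$; both are the identity near $O$. By Lemma~\ref{charts} the isotopy spreads to the neighbouring fibres, where it keeps its properties.

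Let $\nu:=\dim_\RR T$, and choose $b=c_0>c_1>\dots>c_{\nu+1}=a$. Starting from $Q_0:=Q$, we proceed as follows for $i=0,\dots,\nu$. Cover $T$ by finitely many open sets, over each of which there is an isotopy that fixes $\psi\langle c_i\rangle$ and moves $\psi\langle c_{i+1}\rangle$ over $Q_i$. Let $Q_{i+1}$ be a compact set containing $Q_i$ and the supports of these isotopies.

Now cover $T$ by $\nu+1$ families of open sets, those in each family being pairwise disjoint, and all so small that they refine every one of the previous covers. Choose continuous functions $\kappa_i:T\to[0,1]$, supported in the $i$-th family, with $\max_i\kappa_i=1$. Over each member of the $i$-th family, run one of the isotopies of stage $i$ up to time $\kappa_i(t)$. This defines a move $H_i$. Put $H:=H_0\circ\dots\circ H_\nu$, which fixes $\psi\langle b\rangle$.

Consider a fibre with $\kappa_i(t)=1$. The moves $H_j$ with $j>i$ fix $\psi\langle c_{i+1}\rangle$. The move $H_i$ takes this set over $Q_i$. The moves $H_j$ with $j<i$ are supported in $Q_i$, and so preserve it. Hence $H(\psi\langle a\rangle)$ contains $Q$ in this fibre.
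\end{proof}

\begin{proof}[Proof of Theorem B]
Necessity is Lemma~\ref{necessary}. For the converse, let $b_j<4\epsilon$ decrease to $\epsilon$. Starting from $\psi_1=\phi$, Lemma~\ref{parameters} gives collars $\psi_j$ such that $\psi_{j+1}=\psi_j$ on $T\times L\times[b_j,4\epsilon)$ and
\[\psi_{j+1}\langle b_{j+1}\rangle\supset\calE\setminus(T\times B_{1/j}).\]
Their limit is a stratified homeomorphism $\psi_\infty:T\times L\times(\epsilon,4\epsilon)\to\calE$ over $T$. It maps the points with last coordinate at most $b_{j+1}$ into $T\times B_{1/j}$. So it extends continuously when we add a cone point to $L\times(\epsilon,4\epsilon)$ at the level $\epsilon$. By compactness the extension is a homeomorphism onto a neighbourhood of $T$ in $X$.
\end{proof}

\begin{proof}[Proof of Theorem A]
The first condition implies the second by Lemma~\ref{necessary}. For the converse we use descending induction on the dimension of the stratum through $x$. Let $\tau$ be a retraction at $x$. At a nearby point $y\in X\setminus T$ it is a submersion on the stratum, so it can be completed to a retraction. This retraction is trivial by induction. Thus the family is equisingular outside $T$, and Theorem~B applies.
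\end{proof}

\section{Embedded equisingularity}

For isolated singularities the following inequality is the criterion of L\^e, Saito and Teissier. The argument below is in the spirit of~\cite{BMM}.

\begin{lema}\label{lst}
Let $f\not\equiv0$ be a holomorphic function on $U$ which vanishes on $T$. If $\tau$ is a topological submersion on $f^{-1}(0)$ near $x$, then $|\partial_tf|\leq C|\partial_zf|$ near $x$ for some constant $C$.
\end{lema}
\begin{proof}
Otherwise there is a non-zero linear form $\ell(t)$ such that $d\ell$ is a limit at $x$ of conormals to the fibres of $f$. Let $j$ be the inclusion of $\{f\neq0\}$ in $U$. All such limits belong to the characteristic variety of $j_!\QQ$~\cite[Section 3]{BMM}. By~\cite[Theorem 3.1]{Ma}, if $d_x\ell$ lies in the characteristic variety of a constructible complex, then $x$ lies in the support of its vanishing cycles along $\ell$. But near $x$ the constant sheaves on $U$ and on $f^{-1}(0)$ have no vanishing cycles along $\ell$. Hence $j_!\QQ$ has none either.
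\end{proof}

\begin{prop}\label{ambient}
Let $X$ be nowhere dense in $U$, and add $\Omega:=U\setminus X$ as a stratum. If the family $U$ is equisingular outside $T$ and the family $X$ is trivial at $x$, then the family $U$ is trivial at $x$.
\end{prop}
\begin{proof}
By Lemma~\ref{necessary} and Theorem~B, we have to show that $\Omega$ has no vanishing homotopy. We apply the previous section to $U$, with $X$ in the role of $X'$. Let $H$ be the union of the components of $(X,x)$ of codimension one. It is a union of strata.

\smallskip
\noindent\textbf{Step 1.} The set $U\setminus H$ has no vanishing homotopy. This is obvious if $H$ is empty, so let $f$ be an equation of $H$. Lemma~\ref{lst} and \L ojasiewicz's inequality give $|f|^\alpha\leq C|\partial_zf|$ for some $\alpha<1$. The vertical vector field
\[v:=-f\,\overline{\partial_zf}/|\partial_zf|^2\]
on $U\setminus H$ satisfies $v(f)=-f$. Its trajectory from a point $w$ therefore has length at most $C'|f(w)|^{1-\alpha}$. For $\epsilon''$ and $T$ small, the trajectories starting in $B_{\epsilon''}$ stay in $B_{\epsilon/2}$.

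Fix $t$ and a small $\delta$. The isotopy of Proposition~\ref{engulf} preserves $H_t$, is the identity near $O$, and carries a neighbourhood $V$ of $X_t\cap\overline B_{\epsilon/2}$ into $B_\delta$. Take a disc in $B_{\epsilon''}\setminus H_t$ with boundary in $B_\delta$. By the conical structure we may assume that the boundary is so close to $O$ that its trajectories stay in $B_\delta$ and miss the support of the isotopy. Let the disc flow along $v$ until it lies in $V$, and then apply the isotopy. This deforms it into $B_\delta$ inside $B_{4\epsilon}\setminus H_t$, with its boundary staying in $B_\delta$. Since $\epsilon$ is arbitrarily small, Step~1 is proved.

\smallskip
\noindent\textbf{Step 2.} Choose $\epsilon'$ again, so that it also serves for $U\setminus H$. As in Lemma~\ref{ends}~(i), the inclusion
\[B_\delta\setminus H_t\subset(E_t\cup\{O\})\setminus H_t\]
is a homotopy equivalence. Remove from both sides the strata of $X_t\setminus H_t$, one at a time and in order of dimension. Each is a closed submanifold, of complex codimension at least $2$, of what remains. So $\pi_0$ and $\pi_1$ do not change. By Lemma~\ref{ends}~(i), the Thom isomorphism and the five lemma, the inclusion remains a homology equivalence for all local coefficients. By Whitehead's theorem $\Omega_t\cap B_\delta\subset\Omega_t\cap E_t$ is a homotopy equivalence, as required.
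\end{proof}

\begin{proof}[Proof of Theorem C]
The first part follows from Proposition~\ref{ambient}, by descending induction on the dimension of the stratum through $x$. In the second part, $\tau$ is a submersion on the strata by Lemma~\ref{necessary}. So $U$ is equisingular outside $T$ by Thom's first isotopy lemma, and Proposition~\ref{ambient} gives the ambient trivialisation.

It remains to treat $R$-equisingularity when $X=f^{-1}(0)$. By Lemma~\ref{lst} the map $(\tau,f)$ is a submersion outside $X$. Thom's condition $a_f$ holds along the Whitney strata of $X\setminus T$~\cite{BMM,Pa}. By Thom's second isotopy lemma~\cite{Mt}, the charts of Lemma~\ref{charts} and the charts $\RR^m\times cQ$ can be chosen to be restrictions of ambient charts which preserve $f$. For the same reason, with $\Lambda:=\{|z|=\epsilon,\ |f_0|<\eta\}$ and $\eta$ small, we can choose $\phi$ to be the restriction of an embedding of $T\times\Lambda\times(\epsilon'/8,5\epsilon)$ which preserves $\tau$ and $f$, and whose last coordinate is the norm.

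The moves in Section~\ref{proofs} were built from these charts alone, through Lemmas~\ref{charts} and~\ref{extend}. So they are restrictions of compactly supported homeomorphisms of
\[\calU:=\{0<|z|<4\epsilon,\ |f|<\eta\}\]
which preserve $\tau$ and $f$ and fix the corresponding parts of the ambient collars. In the limit we get an open embedding $\psi_\infty:T\times\Lambda\times(\epsilon,4\epsilon)\to\calU$. It preserves $\tau$ and $f$, and its image contains $X\cap\calU$.

Choose a continuous function $b:[0,\eta)\to[\epsilon,b_1]$ which takes the value $\epsilon$ exactly at $0$. The open set $R:=\psi_\infty(\{r>b(|f|)\})$ contains $X\cap\calU$ and is trivialised over $T$. On $\calU\setminus R$ the map $(\tau,f)$ is a proper topological submersion onto $T\times\{0<|w|<\eta\}$, whose fibres are compact manifolds with boundary. So it is a fibre bundle~\cite[Essay II]{KS}. Since $T$ is a ball, the trivialisation over $T$ of its boundary extends to the whole bundle (compare the glueing lemma of~\cite[Section 5]{BP}). We obtain a homeomorphism $T\times\calU_0\to\calU$ preserving $\tau$ and $f$. It preserves the complement of $T$ in the compact set $\{|z|\leq b_1,\ |f|\leq\eta/2\}$, and therefore extends to a homeomorphism which is the identity on $T$.
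\end{proof}

\section{Equisingularity at the normalisation and of parametrised germs}

Following~\cite{BP}, a parametrisation is a finite and generically injective germ. A family of them, $\varphi:T\times\CC^n\to T\times\CC^N$, is \emph{topologically $\calA$-equisingular} if homeomorphism germs over $T$ of the source and of the target transform it into $(\mathrm{Id}_T,\varphi_0)$.

\begin{proof}[Proof of Corollary D]
Let $\mathbf n:\hat X\to X$ be the normalisation. By Whitney regularity and (F2), it is a covering over each stratum $A\neq T$. As $\hat X$ is trivial, $\tau$ is a topological submersion on $A$, hence a submersion. So the family is equisingular outside $T$.

The proof of Lemma~\ref{necessary}, with the balls replaced by their preimages, shows that $\mathbf n^{-1}(A)$ has no vanishing homotopy. A relative disc in $A_t$ lifts to the covering. We deform it there and project the deformation back. So $A$ has no vanishing homotopy, and $X$ is trivial by Theorem~B. Theorem~C now gives the first part.

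In the second part $\varphi$ is the normalisation of its image. Apply Theorem~C to the complement of the open stratum in $T\times\CC^n$. It gives a stratified trivialisation of the whole source. By the first part, $X$ has a stratified ambient trivialisation $\Phi$. By (F2), the restriction $\Phi:T\times X_0\to X$ lifts to a homeomorphism germ $\Psi$ of $T\times\CC^n$ over $T$, and $\varphi\circ\Psi=\Phi\circ(\mathrm{Id}_T,\varphi_0)$.
\end{proof}

For surfaces in $\CC^3$, equisingularity at the singular locus implies Whitney regularity outside $T$, since the transversal sections form $\mu$-constant families of plane curves. In that case the first part of Corollary~D is the local form of~\cite[Theorem B]{BP}.

\begin{thebibliography}{BMM}

\bibitem[AC]{AC} N. A'Campo, \emph{Le nombre de Lefschetz d'une monodromie}, Indag. Math. 35 (1973).

\bibitem[BMM]{BMM} J. Brian\c{c}on, Ph. Maisonobe, M. Merle, \emph{Localisation de syst\`emes diff\'erentiels, stratifications de Whitney et condition de Thom}, Invent. Math. 117 (1994).

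\bibitem[BS]{BS} J. Brian\c{c}on, J.-P. Speder, \emph{La trivialit\'e topologique n'implique pas les conditions de Whitney}, C. R. Acad. Sci. Paris 280 (1975).

\bibitem[vdD]{vdD} L. van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge University Press, 1998.

\bibitem[EK]{EK} R. D. Edwards, R. C. Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971).

\bibitem[EH]{EH} M. Enokizono, K. Hashizume, \emph{Minimal model program for log canonical pairs on complex analytic spaces}, arXiv:2404.05126.

\bibitem[Bo]{Bo} J. Fern\'andez de Bobadilla, \emph{Topological equisingularity of hypersurfaces with 1-dimensional critical set}, Adv. Math. 248 (2013).

\bibitem[BP]{BP} J. Fern\'andez de Bobadilla, M. Pe Pereira, \emph{Equisingularity at the normalisation}, J. Topol. 1 (2008).

\bibitem[Fu1]{Fu1} O. Fujino, \emph{Minimal model program for projective morphisms between complex analytic spaces}, arXiv:2201.11315.

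\bibitem[Fu2]{Fu2} O. Fujino, \emph{On finiteness of relative log pluricanonical representations}, preprint, 2025.

\bibitem[GM]{GM} M. Goresky, R. MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem[GS]{GS} G.-M. Greuel, J. H. M. Steenbrink, \emph{On the topology of smoothable singularities}, Proc. Sympos. Pure Math. 40, Part 1 (1983).

\bibitem[Ki]{Ki} H. C. King, \emph{Topological type in families of germs}, Invent. Math. 62 (1980).

\bibitem[KS]{KS} R. C. Kirby, L. C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies 88, 1977.

\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge University Press, 2013.

\bibitem[KM]{KM} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[La]{La} A. Langer, \emph{Logarithmic orbifold Euler numbers of surfaces with applications}, Proc. London Math. Soc. 86 (2003).

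\bibitem[LR]{LR} L\^e D. T., C. P. Ramanujam, \emph{The invariance of Milnor's number implies the invariance of the topological type}, Amer. J. Math. 98 (1976).

\bibitem[LT]{LT} L\^e D. T., B. Teissier, \emph{Cycles \'evanescents, sections planes et conditions de Whitney II}, Proc. Sympos. Pure Math. 40, Part 2 (1983).

\bibitem[Ma]{Ma} D. B. Massey, \emph{Perverse cohomology and the vanishing index theorem}, Topology Appl. 125 (2002); arXiv:math/0007047.

\bibitem[Mt]{Mt} J. Mather, \emph{Notes on topological stability}, Bull. Amer. Math. Soc. 49 (2012).

\bibitem[Mu]{Mu} D. Mumford, \emph{The topology of normal singularities of an algebraic surface and a criterion for simplicity}, Publ. Math. IH\'ES 9 (1961).

\bibitem[OA]{OA} OpenAI, \emph{Topological triviality of $\mu$-constant families of surface singularities}, preprint, September 2026, github.com/openai/math.

\bibitem[Pa]{Pa} A. Parusi\'nski, \emph{Limits of tangent spaces to fibres and the $w_f$ condition}, Duke Math. J. 72 (1993).

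\bibitem[Qu]{Qu} F. Quinn, \emph{Homotopically stratified sets}, J. Amer. Math. Soc. 1 (1988).

\bibitem[Ru]{Ru} T. B. Rushing, \emph{Topological embeddings}, Academic Press, 1973.

\bibitem[Si]{Si} L. C. Siebenmann, \emph{Deformation of homeomorphisms on stratified sets}, Comment. Math. Helv. 47 (1972).

\bibitem[St]{St} J. Stallings, \emph{The piecewise-linear structure of Euclidean space}, Proc. Cambridge Philos. Soc. 58 (1962).

\bibitem[Ste]{Ste} J. H. M. Steenbrink, \emph{Mixed Hodge structures associated with isolated singularities}, Proc. Sympos. Pure Math. 40, Part 2 (1983).

\bibitem[Ti]{Ti} J. G. Timourian, \emph{The invariance of Milnor's number implies topological triviality}, Amer. J. Math. 99 (1977).

\end{thebibliography}
\end{document}
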